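\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Coker}{\operatorname{Coker}}
\newcommand{\Ker}{\operatorname{Ker}}
\newcommand{\rad}{\operatorname{rad}}
\newcommand{\add}{\operatorname{add}}
\newcommand{\rep}{\operatorname{rep}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bg}{\mathbf{g}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cZ}{\mathcal{Z}}

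\begin{document}

\title[Tame algebras and components of type $\bZ A_\infty$]{Tame self-injective algebras and tame Jacobian algebras have no components of type $\bZ A_\infty$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Auslander--Reiten components of type $\bZ A_\infty$ are typical of wild algebras, and they are expected never to occur for tame ones. We prove this for all self-injective algebras and all $2$-Calabi--Yau tilted algebras, in any characteristic. The proof combines two results valid for every tame algebra. The first $m$ modules along the boundary of such a component have average dimension $O((\log m)^2)$, whereas there are only polynomially many indecomposable modules which have few self-extensions and are not fixed by the Auslander--Reiten translation. As an application, we list the possible shapes of the components for both classes of algebras.
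\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Over a tame algebra, the Auslander--Reiten translation $\tau$ fixes almost all indecomposable modules of any given dimension \cite{CB}. This theorem of W.~Crawley-Boevey underlies the proof by P.-G.~Plamondon and T.~Yurikusa \cite{PY} that the $\bg$-vector fan of a tame algebra is dense. That proof shows that one-parameter families of modules behave like closed curves on a surface, even when no surface is in sight.

One would like to know whether the remaining modules, which play the part of arcs, are as well behaved. A basic test is the shape of their Auslander--Reiten components. Every regular component of a connected wild hereditary algebra has type $\bZ A_\infty$ \cite{Rin}, and it has long been expected that a tame algebra has no such component. Crawley-Boevey's theorem does not decide the question, since such a component may have only finitely many modules in each dimension. We settle it for two large classes of algebras. The second one contains all finite-dimensional Jacobian algebras, with loops, $2$-cycles and degenerate potentials allowed.

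\begin{theorem}[Theorems \ref{theo::selfinjective} and \ref{theo::CY}]\label{theo::main}
Let $\Lambda$ be a tame algebra over an algebraically closed field.
\begin{enumerate}
\item If $\Lambda$ is self-injective, then no component of its stable Auslander--Reiten quiver has type $\bZ A_\infty$.
\item If $\Lambda$ is $2$-Calabi--Yau tilted, then no component of its Auslander--Reiten quiver has type $\bZ A_\infty$.
\end{enumerate}
\end{theorem}

Thus a self-injective algebra with a component of type $\bZ A_\infty$ is wild. This was known for blocks of group algebras by the work of K.~Erdmann \cite{Er1,Er2}, and for special biserial algebras by \cite{BR,ES}; these results rest on a classification of the algebras or of their modules. Other wildness criteria for self-injective algebras, such as those of \cite{Fa,BEPW}, use finite generation of cohomology. Theorem~\ref{theo::main} needs neither a classification nor a hypothesis on cohomology. It leads to the following description.

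\begin{corollary}[Section \ref{sect::shapes}]\label{coro::shapes}
Let $\Gamma$ be an infinite component of the stable Auslander--Reiten quiver of a tame self-injective algebra, or a regular component of a tame $2$-Calabi--Yau tilted algebra. Then $\Gamma$ is a tube, or it is isomorphic to $\bZ A_\infty^\infty$, to $\bZ D_\infty$, or to $\bZ\Delta$ with $\Delta$ Euclidean. The last case does not occur if $\Gamma$ is regular.
\end{corollary}

Theorem~\ref{theo::main} comes from two results which hold for all tame algebras. A component of type $\bZ A_\infty$ contains an \emph{infinite wing} (Definition~\ref{defi::wing}), whose \emph{mouth} is a sequence of modules $X_a=\tau^{-a}X_0$ on the boundary of the component. The first result says that these modules grow extremely slowly.

\begin{theorem}[Theorem \ref{theo::growth}]\label{theo::growthIntro}
Let $(X_a)_{a\geq0}$ be the mouth of an infinite wing over a tame algebra $\Lambda$. For all $s\geq0$, the average of $\dim X_a$ over $0\leq a<2^s$ is at most
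\[
\big(\sqrt{\dim X_0}+2s\dim\Lambda\big)^2 .
\]
\end{theorem}

The second one is modelled on the fact that $\tau$-rigid modules are determined by their $\bg$-vectors \cite{DK,AIR}.

\begin{theorem}[Corollary \ref{coro::count}]\label{theo::countIntro}
Let $\Lambda$ be tame. There is a constant $C$ such that, for all $d\geq2$ and $e\geq0$, there are at most $d^{C(e+1)}$ isomorphism classes of indecomposable modules $X$ with
\[
\dim X\leq d,\qquad \dim\Ext^1_\Lambda(X,X)\leq e,\qquad \tau X\not\cong X .
\]
\end{theorem}

These two statements are incompatible when the dimension of $\Ext^1_\Lambda(X_a,X_a)$ is bounded, which is the case for the algebras of Theorem~\ref{theo::main}. We do not exclude $\bZ A_\infty$ for an arbitrary tame algebra. In that generality we prove only that a counterexample must combine the slow growth of Theorem~\ref{theo::growthIntro} with unbounded self-extensions (Theorem~\ref{theo::general}).

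To prove Theorem~\ref{theo::growthIntro}, we bound $\dim N-\dim\tau N$ in terms of the endomorphism algebra of a module $N$. We then take for $N$ a direct sum of many nested modules of the wing. The key point is that the Loewy length of $\End(N)$ is controlled by the largest summand alone. The bound uses two classical devices: counting parameters by means of pairs consisting of a module and an endomorphism \cite{Kac}, and counting short exact sequences in two ways, as in Riedtmann's formula \cite{Rie}. The proof of Theorem~\ref{theo::countIntro} applies B\'ezout's inequality in spaces of presentations like those of \cite{DF,PY}. It also uses the recent theorem of L.~Chen, Z.~Chen, Y.~Wen and W.~Xia \cite{CCWX} on the representation dimension of tame algebras. Theorems~\ref{theo::main}(2) and~\ref{theo::growthIntro} do not depend on \cite{CCWX}.

Section~\ref{sect::recollections} gathers what we need on tame algebras and presentations. The bound on $\dim N-\dim\tau N$ is established in Section~\ref{sect::inequality} and applied to wings in Section~\ref{sect::wings}. Section~\ref{sect::counting} contains the counting argument. Theorem~\ref{theo::main} and Corollary~\ref{coro::shapes} are deduced in Section~\ref{sect::components}.

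\section*{Notations and conventions}
We fix an algebraically closed field $k$ and a finite-dimensional basic $k$-algebra $\Lambda$, and we put $\lambda=\dim\Lambda$. Modules are finite-dimensional right modules. Unless a subscript says otherwise, $\Hom$, $\End$ and $\Ext$ are taken over $\Lambda$. We write $\Omega$ for the syzygy and $\nu$ for the Nakayama functor. An Auslander--Reiten component is \emph{regular} if it contains no projective and no injective module.

\section{Recollections on tame algebras and presentations}\label{sect::recollections}

\subsection{Tame algebras and varieties of representations}
For a finitely generated algebra $R$, let $\rep_d(R)$ be the variety of $R$-module structures on $k^d$, with its action of $\GL_d$. The algebra $\Lambda$ is \emph{tame} if, for every $d$, there are finitely many morphisms $\mathbb{A}^1\to\rep_d(\Lambda)$ whose images together meet the orbit of every indecomposable module of dimension $d$.

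\begin{theorem}[Theorem D of \cite{CB}]\label{theo::CB}
If $\Lambda$ is tame, then in each dimension there are only finitely many isomorphism classes of indecomposable modules $X$ with $\tau X\not\cong X$.
\end{theorem}

A point of $\rep_d(\Lambda[t])$ is a pair $(M,g)$ with $M\in\rep_d(\Lambda)$ and $g\in\End(M)$. The next lemma restates the usual bound on the number of parameters of a tame algebra; compare \cite{dlP}.

\begin{lemma}\label{lemm::parameters}
If $\Lambda$ is tame, then $\dim\rep_d(\Lambda[t])\leq d^2+d$.
\end{lemma}
\begin{proof}
Taking direct sums, we find finitely many morphisms $\mathbb{A}^m\to\rep_d(\Lambda)$, with $m\leq d$, whose images meet all orbits. On the locus where $\dim\End(M)=r$, the orbits have dimension $d^2-r$. So this locus has dimension at most $d^2-r+d$, and its preimage in $\rep_d(\Lambda[t])$ has dimension at most $d^2+d$.
\end{proof}

\subsection{Presentations with respect to a generator}
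Let $G$ be a generator, that is, a module with $\Lambda\in\add G$.

\begin{definition}
A \emph{$G$-presentation} of a module $X$ is an exact sequence
\[
G_1\xrightarrow{f}G_0\to X\to0,\qquad G_0,G_1\in\add G,
\]
which remains exact under $\Hom(G,-)$. It is \emph{minimal} if it is built from minimal right $\add G$-approximations. Using the minimal one, we put
\[
e_G(X)=\dim\Coker\big(\Hom(G_0,X)\to\Hom(G_1,X)\big).
\]
\end{definition}

We have $e_\Lambda(X)=\dim\Hom(X,\tau X)$; see \cite[Proposition 2.4]{AIR}. If the map $f$ of the minimal presentation is injective, then $e_G(X)\leq\dim\Ext^1(X,X)$. For $G=\Lambda$, the following lemma is part of the theory of \cite{DF}.

\begin{lemma}\label{lemm::orbits}
Let $\Aut(G_0)\times\Aut(G_1)$ act on $\Hom(G_1,G_0)$.
\begin{enumerate}
\item Two $G$-presentations in $\Hom(G_1,G_0)$ with isomorphic cokernels lie in the same orbit.
\item The orbit of the minimal $G$-presentation $f$ of $X$ has codimension $e_G(X)$.
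\end{enumerate}
\end{lemma}
\begin{proof}
The functor $\Hom(G,-)$ turns $G$-presentations into projective presentations over $\End(G)$. Hence each of them is the direct sum of the minimal one, an isomorphism $G'\to G'$ and a map $G''\to0$. The terms $G_0$ and $G_1$ determine $G'$ and $G''$, and (1) follows.

The stabilizer of $f$ is open in the kernel of the linear map $(\alpha,\beta)\mapsto\alpha f-f\beta$ on $\End(G_0)\times\End(G_1)$. So the codimension of the orbit is the dimension of the cokernel of this map. By exactness, $\Hom(G_1,G_0)/f\End(G_1)$ is $\Hom(G_1,X)$, and the image of $\End(G_0)f$ in it is the image of $\Hom(G_0,X)$. This gives (2).
\end{proof}

\begin{theorem}[\cite{CCWX}]\label{theo::repdim}
A tame algebra has representation dimension at most three.
\end{theorem}

By Auslander's description of the representation dimension \cite{Au}, this means that there is a generator-cogenerator $G$ for which every minimal $G$-presentation is injective. For this $G$, we have $e_G(X)\leq\dim\Ext^1(X,X)$ for all modules $X$.

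\section{The dimension of an Auslander--Reiten translate}\label{sect::inequality}

This section proves the following inequality. It will be essential that $N$ may be decomposable.

\begin{proposition}\label{prop::inequality}
Let $\Lambda$ be tame, let $N$ be a non-zero module, and let $J$ be the radical of $\End(N)$. If $J^L=0$ and $r=\dim\End(N)/J$, then
\[
\dim N-\dim\tau N\leq\lambda\sqrt{8rL}.
\]
\end{proposition}

Fix positive integers $x$ and $u$, and put
\[
R=\Lambda[t],\qquad U=(R/t^LR)^u,\qquad d=x\dim N .
\]
As a $\Lambda$-module, $U$ is free of rank $uL$. We will equip $N^x$ with a radical endomorphism, and count the cokernels of morphisms from $U$ to the resulting $R$-module.

\subsection{Two dimension estimates}

\begin{lemma}\label{lemm::quot}
Let $\cQ$ be the variety of surjective linear maps $U\to k^q$ whose kernel is an $R$-submodule. Then $\dim\cQ\leq q^2+\lambda^2u^2L$.
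\end{lemma}
\begin{proof}
The variety $\cQ$ is a $\GL_q$-bundle over a variety of submodules $K\subset U$, whose tangent space at $K$ embeds in $\Hom_R(K,U/K)$. Over the principal ideal domain $k[t]$, the module $U$ is generated by $\lambda u$ elements, and hence so is $K$. Therefore $\dim\Hom_R(K,U/K)\leq\lambda u\dim U=\lambda^2u^2L$.
\end{proof}

\begin{lemma}\label{lemm::extensions}
Let $Q$ be a quotient $R$-module of $U$, of dimension $q$. Let $M'$ be an $R$-module of dimension $d'$ which, as a $\Lambda$-module, is the cokernel of a morphism $\Lambda^{uL}\to N^x$. Then the $R$-module structures on the vector space $Q\oplus M'$ with submodule $Q$ and quotient $M'$ form a vector space of dimension at most
\[
qd'+ux\dim\tau N+\lambda u^2L .
\]
\end{lemma}
\begin{proof}
Let $t_Q$ and $t'$ be the actions of $t$ on $Q$ and $M'$. Let $\alpha$ be the operator $\eta\mapsto t_Q\eta-\eta t'$ on $\Ext^1(M',Q)$. A structure as in the statement is a pair $(z,h)$, where $z$ is a cocycle defining an extension of $\Lambda$-modules, and $h\in\Hom_k(M',Q)$ has coboundary $t_Qz-zt'$. Such an $h$ exists if and only if the class of $z$ lies in $\Ker\alpha$, and it is then unique up to an element of $\Hom(M',Q)$. The coboundaries form a space of dimension $qd'-\dim\Hom(M',Q)$. Hence the pairs $(z,h)$ form a space of dimension $qd'+\dim\Ker\alpha$.

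It remains to bound $\dim\Ker\alpha$. Adding $uL$ free relations to the minimal projective presentation of $N^x$ gives a projective presentation $P_1\to P_0$ of $M'$. For a $\Lambda$-module $Z$, put
\[
E(Z)=\Coker\big(\Hom(P_0,Z)\to\Hom(P_1,Z)\big).
\]
The transpose of $N$ has the same dimension as $\tau N$, so
\[
\dim E(\Lambda)\leq x\dim\tau N+\lambda uL .
\]
A lift of $t'$ to the presentation defines a natural endomorphism $\gamma$ of $E$. For an $R$-module $Z$, let $\alpha_Z$ be the operator $E(t_Z)-\gamma$ on $E(Z)$. The space $\Ext^1(M',Q)$ is contained in $E(Q)$, and $\alpha$ is the restriction of $\alpha_Q$. Moreover, $E(U)\to E(Q)$ is surjective and intertwines $\alpha_U$ with $\alpha_Q$. Thus
\[
\dim\Ker\alpha\leq\dim\Ker\alpha_Q=\dim\Coker\alpha_Q\leq\dim\Coker\alpha_U .
\]
Finally, $E(U)=E(\Lambda)\otimes_k(k[t]/t^L)^u$ and $\alpha_U=1\otimes t-\gamma\otimes1$. So $\Coker\alpha_U$ is spanned by the elements of degree zero in $t$, and it has dimension at most $u\dim E(\Lambda)$.
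\end{proof}

\subsection{Proof of Proposition~\ref{prop::inequality}}
Put $n=\dim N-\dim\tau N$. We may assume that $n>0$. Let $\cZ\subset\rep_d(R)$ be the set of pairs $(M,g)$ with $M\cong N^x$ and $g\in\rad\End(M)$. It is a vector bundle of rank $x^2\dim J$ over the orbit of $N^x$, so
\[
\dim\cZ=d^2-x^2r .
\]
On $\cZ$ we have $g^L=0$, and therefore $\Hom_R(U,(M,g))\cong M^u$. The triples $(M,g,\varphi)$, with $(M,g)\in\cZ$ and $\varphi\in\Hom_R(U,(M,g))$, thus form an irreducible variety of dimension $d^2-x^2r+ud$.

Let $q$ be the generic rank of $\varphi$ on this variety, and put $d'=d-q$. Let $\cT$ be the set of triples for which the image of $\varphi$ is the standard subspace $k^q\subset k^d$. Since $\GL_d$ acts transitively on the Grassmannian of $q$-dimensional subspaces,
\[
\dim\cT=d^2-x^2r+ud-qd' .
\]
Consider the morphism
\[
\cT\to\rep_{d'}(R)\times\cQ,\qquad(M,g,\varphi)\mapsto(\Coker\varphi,\varphi).
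\]
The map $\varphi$ determines the $R$-module structure on $k^q$. So every non-empty fibre lies in a space of the kind described in Lemma~\ref{lemm::extensions}. Lemmas~\ref{lemm::parameters}, \ref{lemm::quot} and~\ref{lemm::extensions} give
\[
\dim\cT\leq(d'^2+d')+(q^2+\lambda^2u^2L)+(qd'+ux\dim\tau N+\lambda u^2L).
\]
Since $d^2=q^2+2qd'+d'^2$, comparing the two expressions yields
\[
uxn\leq x^2r+2\lambda^2u^2L+x\dim N .
\]
Divide by $x^2$, and let $x$ and $u$ tend to infinity with $u/x\to n/(4\lambda^2L)$. We obtain $n^2\leq8\lambda^2rL$. \qed

\begin{corollary}\label{coro::orbit}
If $\Lambda$ is tame and $M$ is indecomposable, then $\dim\tau^jM=O(j^2)$ as $j\to\pm\infty$.
\end{corollary}
\begin{proof}
For an indecomposable $N$, we can take $r=1$ and $L=\dim N$. This gives $\sqrt{\dim N}\leq\sqrt{\dim\tau N}+\lambda\sqrt8$, which settles the case $j\to-\infty$. The other case follows by duality, since $\Lambda^{\mathrm{op}}$ is tame.
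\end{proof}

\section{Growth along a wing}\label{sect::wings}

\begin{definition}\label{defi::wing}
An \emph{infinite wing} is a family $(X[a,b])_{0\leq a\leq b}$ of pairwise non-isomorphic indecomposable modules admitting almost split sequences
\begin{equation}\label{eq::mesh}
0\to X[a,b]\to X[a,b+1]\oplus X[a+1,b]\to X[a+1,b+1]\to0
\end{equation}
for all $0\leq a\leq b$, where $X[b+1,b]=0$. Its \emph{mouth} is the sequence of modules $X_a=X[a,a]$.
\end{definition}

A regular component of type $\bZ A_\infty$ contains an infinite wing. So does a stable component of type $\bZ A_\infty$ of a self-injective algebra, because only finitely many almost split sequences have a projective summand in their middle term.

\begin{theorem}\label{theo::growth}
Let $(X_a)_{a\geq0}$ be the mouth of an infinite wing over a tame algebra, and let $\mu_s$ be the average of $\dim X_a$ over $0\leq a<2^s$. Then $\sqrt{\mu_s}\leq\sqrt{\dim X_0}+2\lambda s$.
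\end{theorem}

The proof occupies the rest of this section. We fix an infinite wing.

\subsection{Lifting and extending morphisms}
The facts in this subsection are standard; compare \cite{Rin}. Induction on $b-a$ using \eqref{eq::mesh} gives
\begin{equation}\label{eq::additive}
\dim X[a,b]=\dim X_a+\dots+\dim X_b .
\end{equation}
Irreducible morphisms $X[0,b]\to X[0,b+1]$ are therefore injective. We choose such morphisms and view them as inclusions $F_0\subset F_1\subset\cdots$, where $F_b=X[0,b]$. We also put $F_{-1}=0$.

\begin{lemma}\label{lemm::filtration}
We may identify $X[a,b]$ with $F_b/F_{a-1}$ in such a way that the maps in \eqref{eq::mesh} are, up to sign, the canonical inclusions and projections.
\end{lemma}
\begin{proof}
We first show, by induction on $b$, that
\[
0\to F_b\to F_{b+1}\oplus F_b/F_0\to F_{b+1}/F_0\to0
\]
is almost split. This is clear for $b=0$. If it holds for $b-1$, then $F_b/F_0\cong X[1,b]$ and the projection $F_b\to F_b/F_0$ is irreducible. The two maps starting at $F_b$ are then irreducible, and their targets are the two non-isomorphic middle terms of \eqref{eq::mesh}. So they form a minimal left almost split map, as required. In particular, the inclusions $F_b/F_0\subset F_{b+1}/F_0$ are irreducible for $b\geq1$. We can now repeat the argument with this chain, and conclude by induction on $a$.
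\end{proof}

\begin{lemma}\label{lemm::lifting}
Let $Z$ be indecomposable.
\begin{enumerate}
\item Let $a\geq1$, and assume that $Z\not\cong X[a,b']$ for $a\leq b'<b$. Then every non-isomorphism $Z\to X[a,b]$ lifts along $X[a-1,b]\to X[a,b]$.
\item Assume that $Z\not\cong X[a',b]$ for $a\leq a'\leq b$. Then every morphism $X[a,b]\to Z$ extends along $X[a,b]\to X[a,b+1]$.
\end{enumerate}
\end{lemma}
\begin{proof}
For (1), use the almost split sequence ending at $X[a,b]$. It expresses the given morphism as the sum of one which lifts and one which factors through $X[a,b-1]$. If $b=a$, we are done. Otherwise, the morphism $Z\to X[a,b-1]$ is not invertible, so it lifts to $X[a-1,b-1]\subset X[a-1,b]$ by induction on $b$. Statement (2) is proved in the same way, using the sequence starting at $X[a,b]$ and descending induction on $a$.
\end{proof}

\subsection{Nested modules}
Fix $m\geq1$, and put
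\[
M_i=X[m-i,m+i]\quad(0\leq i<m),\qquad N=M_0\oplus\dots\oplus M_{m-1}.
\]
The largest summand is $M=M_{m-1}=X[1,2m-1]$. The following lemma is the key step.

\begin{lemma}[Nested modules]\label{lemm::nested}
The radical $J$ of $\End(N)$ satisfies $J^{\dim M}=0$.
\end{lemma}
\begin{proof}
Let $M_i'=X[1,m+i]\subset M$, and let $\pi_i\colon M_i'\to M_i$ be the projection. We claim that for every non-isomorphism $h\colon M_i\to M_j$ there is a non-invertible $\tilde h\in\End(M)$ such that
\begin{equation}\label{eq::lift}
\tilde h(M_i')\subset M_j'\qquad\text{and}\qquad\pi_j\circ\tilde h|_{M_i'}=h\circ\pi_i .
\end{equation}

First, lift $h$ successively along the projections $X[a-1,m+j]\to X[a,m+j]$, for $a=m-j,\dots,2$. Lemma~\ref{lemm::lifting}(1) applies at each step. Indeed, suppose that $M_i\cong X[a,b]$ with $a\leq m-j$ and $b\leq m+j$. Then $i\geq j$ and $i\leq j$, so $(a,b)=(m-j,m+j)$. This concerns only the first step, where the morphism to be lifted is the non-isomorphism $h$. We obtain a lift $h'\colon M_i\to M_j'\subset M$ of $h$.

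Next, extend $h'\colon M_i\to M$ along the inclusions $X[m-i,b]\to X[m-i,b+1]$, for $b=m+i,\dots,2m-2$. Lemma~\ref{lemm::lifting}(2) applies with $Z=M$, since $b<2m-1$. Let $\tilde h$ be the composition of the projection $M\to X[m-i,2m-1]$ with this extension. It satisfies \eqref{eq::lift}. If $i<m-1$, it is not injective. If $i=m-1$, it equals $h'$, which is either $h$ or a map into a proper submodule of $M$. The claim is proved.

Condition \eqref{eq::lift} is compatible with composition. Since $M$ is indecomposable, any product of $\dim M$ non-invertible endomorphisms of $M$ vanishes. The $\pi_i$ being surjective, so does any composition of $\dim M$ non-isomorphisms between the $M_i$.
\end{proof}

\subsection{Proof of Theorem~\ref{theo::growth}}
Take $m=2^s$. Since $\tau M_i=X[m-i-1,m+i-1]$, equation \eqref{eq::additive} gives
\[
\dim N-\dim\tau N=\sum_{i=0}^{m-1}\big(\dim X_{m+i}-\dim X_{m-1-i}\big)=2m(\mu_{s+1}-\mu_s).
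\]
It also gives $\dim M\leq2m\mu_{s+1}$. The module $N$ is a sum of $m$ pairwise non-isomorphic indecomposables. By Lemma~\ref{lemm::nested}, Proposition~\ref{prop::inequality} applies with $r=m$ and $L=2m\mu_{s+1}$, and we get
\[
2m(\mu_{s+1}-\mu_s)\leq4\lambda m\sqrt{\mu_{s+1}} .
\]
The factor $m$ cancels, and it follows that $\sqrt{\mu_{s+1}}\leq\sqrt{\mu_s}+2\lambda$. As $\mu_0=\dim X_0$, the theorem follows by induction on $s$. \qed

\section{Counting modules with few self-extensions}\label{sect::counting}

\begin{theorem}\label{theo::count}
Let $\Lambda$ be tame and let $G$ be a generator. There is a constant $C$ such that, for all $d\geq2$ and $e\geq0$, there are at most $d^{C(e+1)}$ isomorphism classes of indecomposable modules $X$ with $\dim X\leq d$, $e_G(X)\leq e$ and $\tau X\not\cong X$.
\end{theorem}

\begin{corollary}\label{coro::count}
The same statement holds with $\dim\Ext^1(X,X)$ in place of $e_G(X)$.
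\end{corollary}
\begin{proof}
Take the generator provided by Theorem~\ref{theo::repdim}.
\end{proof}

To prove Theorem~\ref{theo::count}, we realize the presentations of these modules as irreducible components, of codimension at most $e$, of a few sets defined by equations of small degree.

\subsection{Sets of bounded degree}
Let $V$ be a finite-dimensional vector space.

\begin{definition}
A \emph{chart of degree at most $D$} is a subset of $V$ of the form
\[
\{q\neq0\}\cap\{p_i=0\text{ for all }i\},
\]
where $q$ and the $p_i$ are polynomials of degree at most $D$. The number of the $p_i$ is not restricted. A subset $\cS\subset V$ \emph{has degree at most $D$} if each point of $\cS$ lies in such a chart which coincides with $\cS\cap\{q\neq0\}$.
\end{definition}

\begin{lemma}\label{lemm::bezout}
A subset $\cS$ of degree at most $D$ has at most $(2D)^c$ irreducible components of codimension $c$ in $V$.
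\end{lemma}
\begin{proof}
The products $qp_i$ coming from all the charts vanish on $\cS$, and $\cS$ is open in their common zero set $Y$. It is thus enough to count the components of $Y$ of codimension $c$. Let $Y'$ be the zero set of $c$ general linear combinations of these products. Every component of $Y'$ which is not contained in $Y$ has codimension $c$. Hence every component of $Y$ of codimension $c$ is a component of $Y'$. By B\'ezout's inequality \cite[Example 12.3.1]{Fu}, the set $Y'$ has at most $(2D)^c$ components.
\end{proof}

We will perform linear algebra on charts. Say that a matrix on a chart has degree at most $D$ if its entries have the form $p/q$ with $\deg p\leq D$. Sums and products of two such matrices have degree at most $2D$, after replacing $q$ by $q^2$.

Let $A$ be such a matrix, with at most $\sigma$ rows and columns, and let $\rho$ be its rank at a chosen point $f_0$ of the chart. Pick a $\rho\times\rho$ minor $\delta$ of $qA$ which does not vanish at $f_0$. Replace $q$ by $q\delta$, and add all minors of $qA$ of size $\rho+1$ to the equations. We call this operation \emph{elimination}. It produces a chart of degree at most $(\sigma+1)D$, which consists of the points of the old chart where $\delta\neq0$ and $A$ has rank $\rho$. On the new chart, Cramer's rule gives a basis of $\Ker A$ and a projection onto $\Coker A$ by matrices of degree at most $(\sigma+1)D$. These matrices have constant one-sided inverses.

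\subsection{Proof of Theorem~\ref{theo::count}}
In this proof, a quantity is \emph{polynomial} if it is at most $d^C$ for a constant $C$ depending only on $\Lambda$ and $G$.

Let $G_1\to G_0$ be the minimal $G$-presentation of a module of dimension at most $d$. Then $\dim G_0\leq(\dim G)^2d$ and $\dim G_1\leq(\dim G)^4d$. So the number of possible pairs $(G_0,G_1)$ is polynomial. Fix one of them, and put $V=\Hom(G_1,G_0)$. For $f\in V$, let $X_f=\Coker f$. The \emph{type} of $f$ is the list of the following numbers:
\begin{enumerate}
\item[(a)] the dimension of the orbit of $f$;
\item[(b)] the dimensions of $X_f$ and $\tau X_f$;
\item[(c)] the dimensions of $\Hom(X_f,S)$ and $\Hom(\Omega X_f,S)$, for each simple module $S$;
\item[(d)] the dimensions of $\End(X_f)$ and $\Hom(X_f,\tau X_f)$;
\item[(e)] the dimension of $\Hom(G,X_f)$, and the ranks of the two maps
\[
\Hom(G,G_1)\to\Hom(G,G_0)\to\Hom(G,X_f).
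\]
\end{enumerate}
The number of types is polynomial. Fix the type of the minimal presentation of one of the modules to be counted. Let $\cS$ be the set of all $f\in V$ of this type such that $X_f$ is indecomposable and $\tau X_f\not\cong X_f$.

By (e), every element of $\cS$ is a $G$-presentation. By Theorem~\ref{theo::CB} and Lemma~\ref{lemm::orbits}(1), the set $\cS$ is therefore a \emph{finite} union of orbits. By (a) and Lemma~\ref{lemm::orbits}(2), these orbits all have the same codimension $c\leq e$. Hence they are the irreducible components of $\cS$. In view of Lemma~\ref{lemm::bezout}, the theorem follows from the next statement.

\begin{lemma}
The set $\cS$ has polynomial degree.
\end{lemma}
\begin{proof}
Let $f_0\in\cS$. Starting from the chart $V$, we perform a sequence of eliminations at $f_0$.

We first eliminate in the linear map $(\alpha,\beta)\mapsto\alpha f-f\beta$, which fixes (a), and then in $f$. This gives matrices for the action of a basis of $\Lambda$ on $X_f$. A space of homomorphisms between modules given by matrices is the kernel of a linear system in their entries. So further eliminations fix the dimensions of the spaces $\Hom(X_f,S)$.

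Let $P_0=\bigoplus_j\varepsilon_j\Lambda\to X_{f_0}$ be a projective cover, sending the idempotent $\varepsilon_j$ to the coordinate vector $v_j$. The assignment $\varepsilon_j\mapsto v_j\varepsilon_j$ defines a morphism $P_0\to X_f$ on the whole chart. Elimination in this morphism adds no equation, since it is surjective at $f_0$. On the resulting chart it is surjective, and hence it is a projective cover by (c). We thus obtain matrices for $\Omega X_f$. Repeating these steps for $\Omega X_f$ gives a minimal projective presentation $P_1\to P_0$ of $X_f$. Elimination in $\nu P_1\to\nu P_0$ then gives matrices for $\tau X_f$. Finally, we eliminate in the linear systems which compute (d) and (e).

The number of operations depends only on $\Lambda$, and all matrices have polynomial size. So the final chart, and all the matrices on it, have polynomial degree. Each set of equations added along the way says precisely that one entry of the type has the same value as at $f_0$. Therefore, inside its open set $\{q\neq0\}$, the chart is the set of all $f$ of the same type as $f_0$.

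On this chart we have bases $(g_j)$ of $\End(X_f)$ and $(h_j)$ of $\Hom(X_f,\tau X_f)$. Put $g=\sum_jy_jg_j$ and $h=\sum_jy_jh_j$, where the $y_j$ are indeterminates. The module $X_f$ is indecomposable if and only if each of its endomorphisms has a single eigenvalue, that is, if and only if
\[
(g\otimes1-1\otimes g)^{d^2}=0 .
\]
The condition $\tau X_f\not\cong X_f$ is automatic if the two numbers in (b) differ, and otherwise it reads $\det h=0$. Taking the coefficients of the monomials in the $y_j$ and clearing denominators, we obtain equations of polynomial degree which cut $\cS$ out of the chart.
\end{proof}

This completes the proof of Theorem~\ref{theo::count}. \qed

\section{Components for self-injective algebras and Jacobian algebras}\label{sect::components}

\subsection{Wings over arbitrary tame algebras}

\begin{theorem}\label{theo::general}
Let $(X_a)_{a\geq0}$ be the mouth of an infinite wing over a tame algebra, and let $G$ be a generator. There is a constant $c>0$ such that, for all large $m$,
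\[
\max_{a<m}e_G(X_a)\geq c\,\frac{\log m}{\log\log m}.
\]
The same holds with $\dim\Ext^1(X_a,X_a)$ in place of $e_G(X_a)$.
\end{theorem}
\begin{proof}
Let $e$ be the maximum in question. Put $s=\lfloor\log_2m\rfloor$ and
\[
d=\big\lceil2(\sqrt{\dim X_0}+2\lambda s)^2\big\rceil .
\]
By Theorem~\ref{theo::growth}, at least half of the modules $X_a$ with $a<2^s$ have dimension at most $d$. They are pairwise non-isomorphic, and none of them is fixed by $\tau$. Theorem~\ref{theo::count}, or Corollary~\ref{coro::count} for the second assertion, gives
\[
2^{s-1}\leq d^{C(e+1)} .
\]
Since $\log d=O(\log s)$, the result follows.
\end{proof}

\subsection{Self-injective algebras}

\begin{theorem}\label{theo::selfinjective}
A tame self-injective algebra has no infinite wing. In particular, it has no stable component of type $\bZ A_\infty$.
\end{theorem}
\begin{proof}
Here $\tau$ is an autoequivalence of the stable module category which commutes with $\Omega$, and $\Ext^1(X,X)\cong\underline{\Hom}(\Omega X,X)$. So the dimension of $\Ext^1(X_a,X_a)$ would be constant along the mouth of an infinite wing. This contradicts Theorem~\ref{theo::general}.
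\end{proof}

\subsection{Jacobian algebras}
The algebra $\Lambda$ is \emph{$2$-Calabi--Yau tilted} if it is the endomorphism algebra of a cluster-tilting object $T$ in a Hom-finite, Krull--Schmidt, $2$-Calabi--Yau triangulated category $\cC$. We write $\Sigma$ for the suspension of $\cC$. Every finite-dimensional Jacobian algebra of a quiver with potential is of this form \cite{Am}.

\begin{theorem}\label{theo::CY}
A tame $2$-Calabi--Yau tilted algebra has no infinite wing. In particular, it has no component of type $\bZ A_\infty$.
\end{theorem}
\begin{proof}
The functor $H=\Hom_\cC(T,-)$ induces an equivalence from $\cC/(\Sigma T)$ to the category of $\Lambda$-modules \cite{KR}. If $Z$ has no summand in $\add\Sigma T$, then
\[
H\Sigma Z\cong\tau HZ\qquad\text{and}\qquad\dim\Hom_\cC(Z,\Sigma Z)=2\dim\Hom(HZ,\tau HZ);
\]
see \cite{KR} and \cite[Section 4]{AIR}. Suppose that $(X_a)$ is the mouth of an infinite wing, and let $Z_a$ be the indecomposable object with $HZ_a\cong X_a$. Then $\Sigma Z_{a+1}\cong Z_a$. Hence $e_\Lambda(X_a)=\dim\Hom(X_a,\tau X_a)$ does not depend on $a$. This contradicts Theorem~\ref{theo::general} for $G=\Lambda$.
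\end{proof}

\subsection{Shapes of components}\label{sect::shapes}
We now prove Corollary~\ref{coro::shapes}. The method is that of subadditive functions \cite{HPR,We}; see \cite{KZ} for a closely related statement on modules of finite complexity.

If $\Gamma$ contains a $\tau$-periodic module, then, being infinite, it is a tube \cite{HPR}. Assume that it contains none. The function $\dim$ is subadditive on $\Gamma$, and additive on all but finitely many meshes. It is unbounded on every $\tau$-orbit by Theorem~\ref{theo::CB}. By Zhang's theorem \cite{Zh}, a connected stable translation quiver with no periodic vertex and with an unbounded subadditive function has the form $\bZ\Delta$. So $\Gamma\cong\bZ\Delta$ for a connected locally finite quiver $\Delta$.

Let $M_y$ be the module at the vertex $(0,y)$ of $\bZ\Delta$. For $1/2\leq\theta<1$, the sum
\[
F_\theta(y)=\sum_{j\in\bZ}\theta^{|j|}\dim\tau^jM_y
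\]
converges by Corollary~\ref{coro::orbit}. Summing the mesh inequalities gives
\[
(1+\theta^{-1})F_\theta(y)\geq\theta\sum_{y\,-\,z}F_\theta(z),
\]
where the sum runs over the edges of $\Delta$ at $y$. In particular, the ratio of the values of $F_\theta$ at adjacent vertices lies between $1/6$ and $6$. Normalize $F_\theta$ at one vertex, and take a pointwise limit along a suitable sequence $\theta\to1$. We obtain a positive function $F$ with $2F(y)\geq\sum_{y\,-\,z}F(z)$ for all $y$. Pairing this inequality with the null root shows that $\Delta$ does not properly contain a Euclidean diagram. Thus the underlying graph of $\Delta$ is Dynkin, Euclidean, $A_\infty$, $A_\infty^\infty$ or $D_\infty$ \cite{HPR}.

In the Dynkin case, a function on $\bZ\Delta$ which is additive on almost all meshes cannot be positive everywhere. The case $A_\infty$ is excluded by Theorem~\ref{theo::main}. Finally, suppose that $\Gamma$ is regular and $\Delta$ is Euclidean. Then $\dim$ is additive on all meshes. A suitable power of the Coxeter transformation translates each vector by a multiple of the null root, so positivity in both directions forces $\dim$ to be $\tau$-periodic. This contradicts the fact that it is unbounded. \qed

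\end{document}
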